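\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\St}{{\mathrm{St}}}
\newcommand{\Kl}{{\mathrm{Kl}}}
\newcommand{\gs}{{\mathfrak g}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

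\begin{document}

\title{The optimal expansion threshold for $\SL_2$ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a subset of $\SL_2(\BF_q)$ with much more than $q^{3/2}$ elements is a strong spectral expander if and only if it does not concentrate on a coset of a Borel subgroup. The quasirandomness method needs more than $q^2$ elements, and the threshold $q^{3/2}$ is optimal when $q$ is a square. The result follows from a sharp fourth moment bound for the matrix coefficients of $\GL_2(\BF_q)$. Its proof combines a reciprocity identity for invariant trilinear forms, the distribution of commutators, and Deligne's theorem for Kloosterman sheaves.
\end{abstract}

\keywords{spectral gap, quasirandom group, matrix coefficient, trilinear form, Kloosterman sheaf}
\subjclass[2020]{20C33, 05C48, 11T23, 11B30}

\maketitle
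\tableofcontents

\section{Introduction}

\subsection{Background and main theorem}

Deciding which subsets of a finite group are expanders is a central problem in arithmetic combinatorics. Let $q$ be a prime power and let $\mu$ be a probability measure on $\SL_2(\BF_q)$. We write $\lambda(\mu)$ for the norm of convolution by $\mu$ on the functions of mean zero, and $\|\mu\|_2^2=\sum_g\mu(g)^2$. Every non-trivial irreducible representation of $\SL_2(\BF_q)$ has dimension at least $(q-1)/2$. Hence the Plancherel formula gives
\begin{equation}\label{gowers}
\lambda(\mu)^2\leq 2q(q+1)\|\mu\|_2^2 .
\end{equation}
This is the quasirandomness bound of Sarnak--Xue \cite{SX91} and Gowers \cite{Go08} (see also \cite{BNP08}). For the uniform measure on a set $A$, it is non-trivial only if $|A|>q^2$.

The exponent $2$ is forced by the Borel subgroups. We measure concentration on their cosets by
$$\beta(\mu):=\max_{x,y\in\BP^1(\BF_q)}\mu(\{g: gx=y\}).$$
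By Dickson's classification, a proper subgroup which lies in no Borel subgroup has $O(q^{3/2})$ elements. It is therefore natural to ask whether \eqref{gowers} has an analogue with threshold $q^{3/2}$ when $\beta(\mu)$ is small.

Below $q^2$, the general tool is the flattening method of Bourgain and Gamburd \cite{BG08}. It rests on the product theorem of Helfgott \cite{He08}, and it extends to all finite fields (see \cite{Di11}, \cite{BGGT15}). If $|A|\geq q^{3/2+\varepsilon}$ and $\beta\leq q^{-\varepsilon}$, it gives $\lambda\ll_\varepsilon q^{-c(\varepsilon)}$ for some $c(\varepsilon)>0$. This method needs a power saving in both hypotheses, and the constants that it produces are extremely small (see \cite{Ko13}). For $\SL_2(\mathbb Z/c\mathbb Z)$ with $c$ composite, Pascadi \cite{Pa25} strengthened the Plancherel argument by an amplifier built from normal subgroups. He raised the question of finding a useful amplifier for prime moduli, where such subgroups are not available \cite[Section 2.5]{Pa25}.

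In this paper, we obtain the analogue of \eqref{gowers} with the threshold $q^{3/2}$, uniformly over all finite fields.

\begin{thm}\label{gap}
There is an absolute constant $C$ such that, for every prime power $q$ and every probability measure $\mu$ on $\SL_2(\BF_q)$, we have
$$\lambda(\mu)^2\leq 4\beta(\mu)+Cq^{3/4}\|\mu\|_2 .$$
In particular, for the uniform measure on a non-empty set $A$, we have
$$\beta(A)-\frac1{q+1}\leq\lambda(A)\ll\beta(A)^{1/2}+\Big(\frac{q^{3/2}}{|A|}\Big)^{1/4}.$$
\end{thm}

\begin{rmk}\label{sharp1}
If $|A|/q^{3/2}\to\infty$, then $\lambda(A)\to0$ if and only if $\beta(A)\to0$. The size condition cannot be weakened. For square $q$ and fixed $K\geq1$, a union $A$ of $K$ left cosets of $\SL_2(\BF_{\sqrt q})$ has $|A|\sim Kq^{3/2}$, $\beta(A)\to0$ and $\lambda(A)^2\geq 1/K-o(1)$ (see Section \ref{sec:sharp}). We do not know the best exponent in place of $1/4$. For prime $q$, we do not expect the threshold to be optimal.
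\end{rmk}

Theorem \ref{gap} is a consequence of an estimate for matrix coefficients. Let $(\rho,V)$ be an irreducible unitary representation of $\GL_2(\BF_q)$ with $\dim V>1$. For $x\in\BP^1(\BF_q)$, let $N_x$ be the group of unipotent matrices fixing $x$. Let $P_x$ be the orthogonal projection of $V$ onto the $N_x$-fixed vectors. It has rank at most two. For $v,w\in V$, we put
$$\Delta_{v,w}(g):=\sum_{x\in\BP^1(\BF_q)}|\langle\rho(g)P_xv,w\rangle|^2 .$$

\begin{thm}\label{fourth}
For all unit vectors $v,w\in V$, we have
$$\sum_{g\in\PGL_2(\BF_q)}\Big(|\langle\rho(g)v,w\rangle|^2-\Delta_{v,w}(g)\Big)^2\ll q^{3/2},$$
with an absolute implied constant.
\end{thm}

\begin{rmk}\label{sharp2}
If $\rho$ is cuspidal, then $P_x=0$, and we get $\sum_g|\langle\rho(g)v,w\rangle|^4\ll q^{3/2}$ for all unit vectors. Schur orthogonality gives only $q^2$. The bound of Theorem \ref{fourth} is attained for the Steinberg representation when $q$ is a square. The theorem is a global hypercontractive inequality in rank one. For such inequalities on $\SL_n(\BF_q)$ with $n$ large, see \cite{EKL24}.
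\end{rmk}

We give two applications. The first one concerns products of sets.

\begin{cor}\label{cover}
There is an absolute constant $C_1$ with the following property. Let $k\geq3$ and let $A_1,\dots,A_k\subset\SL_2(\BF_q)$ satisfy
$$|A_i|\geq C_1q^{\frac32+\frac6{k+2}},\qquad \beta(A_i)\leq\tfrac18\,q^{-\frac3{k+2}} .$$
Then $A_1A_2\cdots A_k=\SL_2(\BF_q)$.
\end{cor}

The bound \eqref{gowers} gives this conclusion for $|A_i|\gg q^{2+2/k}$, without a condition on $\beta$. Our size exponent is smaller for $k\geq5$, and it is below $2$ for $k\geq11$. The second application concerns M\"obius transformations.

\begin{cor}\label{mobius}
Let $A,B\subset\BP^1(\BF_q)$, and put $k(g)=|gA\cap B|$ for $g\in\PGL_2(\BF_q)$. Then
\begin{equation}\label{rich}
\sum_{g:\ k(g)\geq\max(16,\,4|A||B|/q)}k(g)^4\ll q^{3/2}|A|^2|B|^2 .
\end{equation}
If $|A|\geq4$, then $A$ determines $\gg\min(q,|A|^4q^{-3/2})$ distinct cross-ratios. In particular, it determines a positive proportion of all cross-ratios once $|A|\geq q^{5/8}$.
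\end{cor}

Both bounds are attained by $A=B=\BP^1(\BF_{\sqrt q})$. In place of $5/8$, the spectral incidence theorem of Vinh \cite{Vi11} gives $2/3$. For prime $q$, incidence geometry gives the smaller exponent $3/5$ \cite{MPRRS19}, and also bounds for rich M\"obius transformations \cite{WW21}. Those methods lose their strength in small characteristic, while Corollary \ref{mobius} holds for every finite field.

\subsection{Outline of methods}

The bound \eqref{gowers} looks at one representation $\rho$ at a time. We pass to $\rho\otimes\overline\rho$, which contains almost every irreducible representation $\sigma$ of $\PGL_2(\BF_q)$ exactly once. Tensor powers are a classical device for matrix coefficients \cite{CHH88}, and $L^4$-norms were used to prove a spectral gap in \cite{LV16}. Let $M_v(\sigma)$ be the squared norm of the $\sigma$-component of $v\otimes\overline v$. These numbers add up to one. Our main estimate is that $M_v(\sigma)\ll q^{-1/2}$, apart from at most two explicit $\sigma$ which account for the term $\Delta_{v,w}$. The rest of $v\otimes\overline v$ is thus spread over at least about $q^{1/2}$ representations. This replaces the dimension $q$ in the Plancherel formula by $q^{3/2}$, so $M_v$ plays the role of an amplifier.

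The number $M_v(\sigma)$ is a finite analogue of the square of a triple product period. We bound it by the strategy developed for triple product $L$-functions by Bernstein and Reznikov \cite{BR10}, Michel and Venkatesh \cite{MV10}, and Blomer, Jana and Nelson \cite{BJN23}. We pair the four factors of $v\otimes\overline v\otimes v\otimes\overline v$ in two ways. This expresses $M_v(\sigma)$ essentially as a linear combination of all the $M_v(\tau)$. They are non-negative with sum one, so it suffices to bound the coefficients.

These coefficients are $6j$ symbols. Classically such symbols are hypergeometric values ${}_4F_3(1)$, and Venkatesh and Wang \cite{VW26} give formulas of this type over local fields. We write our symbols as character sums over commutators. By Mellin inversion, we reach a correlation of two Kloosterman sums of rank four. Square-root cancellation then follows from the work of Deligne and Katz. The computation treats all representations and all characteristics together.

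\medskip
\textbf{Notation.}
We write $F=\BF_q$, $\BP=\BP^1(F)$ and $G=\PGL_2(F)$, so that $|G|=q^3-q$. The symbol $\BE$ denotes the average over $G$. All implied constants are absolute. We fix a non-trivial additive character $e$ of $F$. Characters $\theta$ of $F^\times$ are extended by $\theta(0)=0$. We put $\gs(\theta)=\sum_{t\in F^\times}\theta(t)e(t)$, and $\widehat f(\theta)=\sum_{u\in F^\times}f(u)\theta(u)$ for a function $f$ on $F$. A representation $\sigma$ has character $\chi_\sigma$ and dimension $d_\sigma$, and we write $d=d_\rho$. Both theorems are trivial for bounded $q$, so we assume that $q$ is large in Sections \ref{sec:prelim} and \ref{sec:proof}.

\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Tori and conjugacy classes}

Let $E_+=F\times F$ and $E_-=\BF_{q^2}$ be the two quadratic \'etale algebras over $F$. They carry an involution $a\mapsto\overline a$, a trace $\Tr$ and a norm $\Nm$. For $\epsilon=\pm1$, we put
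$$T_\epsilon:=\{\alpha\in E_\epsilon:\Nm\alpha=1\},\qquad u(\alpha):=\Tr\alpha-2 .$$
The group $T_\epsilon$ is cyclic of order $q-\epsilon$, and $u(\alpha)=0$ only for $\alpha=1$. The map $a\mapsto a/\overline a$ identifies $E_\epsilon^\times/F^\times$ with $T_\epsilon$. We embed $E_\epsilon$ in the matrix algebra $M_2(F)$. We write $t_\alpha\in G$ for the image of any $a\in E_\epsilon^\times$ with $a/\overline a=\alpha$. With $\disc=\tr^2-4\det$, we have
\begin{equation}\label{udisc}
u(a/\overline a)=\frac{(a-\overline a)^2}{\Nm a}=\frac{\disc a}{\det a}.
\end{equation}
Let $n=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For every class function $\phi$ on $G$, we have
\begin{equation}\label{weyl}
\BE_g\,\phi(g)=\frac{\phi(1)}{|G|}+\frac{\phi(n)}q+\sum_{\epsilon=\pm1}\frac1{2|T_\epsilon|}\sum_{\alpha\in T_\epsilon\setminus\{1\}}\phi(t_\alpha).
\end{equation}
The conjugates of the $t_\alpha$ with $\alpha\neq1$ are called \emph{regular}.

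\subsection{Representations of $\PGL_2$ and $\GL_2$}\label{sec:reps}

The character tables used below can be found in \cite[Section 5.2]{FH91} (see also \cite{PS83}).

The linear characters of $G$ are $\omega=\theta\circ\det$ with $\theta^2=1$. We call the other irreducible representations \emph{generic}. They have dimension $q-1$, $q$ or $q+1$. The Steinberg representation $\St$ acts on the functions of mean zero on $\BP$. Its character is $q$ at $1$, is $0$ at $n$, and is $\epsilon$ at $t_\alpha$ for $\alpha\in T_\epsilon\setminus\{1\}$.

A \emph{parameter} is a pair $(\epsilon,\psi)$, where $\psi$ is a character of $T_\epsilon$. It defines a class function $R_{\epsilon,\psi}$ on $G$ by
$$R_{\epsilon,\psi}(1)=q+\epsilon,\quad R_{\epsilon,\psi}(n)=\epsilon,\quad
R_{\epsilon,\psi}(t_\alpha)=\begin{cases}\epsilon\,(\psi+\overline\psi)(\alpha),&\alpha\in T_\epsilon\setminus\{1\},\\ 0,&\alpha\in T_{-\epsilon}\setminus\{1\}.\end{cases}$$
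If $\psi^2\neq1$, this is the character of a generic representation $\sigma(\epsilon,\psi)$. If $\psi^2=1$, then $\psi(\alpha)=\omega(t_\alpha)$ for a unique linear character $\omega$. In this case $R_{\epsilon,\psi}=\chi_{\St\otimes\omega}+\epsilon\omega$, and we put $\sigma(\epsilon,\psi)=\St\otimes\omega$. Every generic representation arises in this way. All characters of $G$ are real. For generic $\sigma$, we have $|\chi_\sigma(g)|\leq2$ if $g\neq1$, and
\begin{equation}\label{torussum}
\sum_{\alpha\in T_\epsilon\setminus\{1\}}\chi_\sigma(t_\alpha)\ll1\qquad(\sigma\not\cong\St,\ \epsilon=\pm1).
\end{equation}
The sum $\Gamma$ of all generic characters is the Gelfand--Graev character. It equals $q^2-1$ at $1$, equals $-1$ at $n$, and vanishes on regular elements.

Now let $\rho$ be as in Theorem \ref{fourth}. If $\rho$ is a twist of $\St$, we put $\rho^\flat=\St$. Otherwise $\rho$ is attached to a character $\xi$ of some $E_\epsilon^\times$ whose restriction $\psi$ to $T_\epsilon$ is non-trivial. It is a principal series if $\epsilon=1$, and cuspidal if $\epsilon=-1$. For $z\in F^\times$ and $a\in E_\epsilon^\times\setminus F^\times$, we have
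$$\chi_\rho(z)=(q+\epsilon)\xi(z),\qquad\chi_\rho(zn)=\epsilon\xi(z),\qquad\chi_\rho(a)=\epsilon(\xi(a)+\xi(\overline a)),$$
and $\chi_\rho$ vanishes on $E_{-\epsilon}^\times\setminus F^\times$. In this case we put $\rho^\flat=\sigma(\epsilon,\psi)$, which is different from $\St$.

We call $\St$ and $\rho^\flat$ \emph{exceptional}, and all other generic representations of $G$ \emph{ordinary}. The rank $r$ of $P_x$ is $2$ for a principal series, $1$ for a twist of $\St$, and $0$ for a cuspidal representation.

\begin{lem}\label{mult}
In the representation $\rho\otimes\overline\rho$ of $G$, every ordinary representation occurs exactly once. Every exceptional one occurs exactly $r$ times, and every linear character occurs at most once.
\end{lem}

\begin{proof}
We compare values on each conjugacy class. If $\rho$ is a twist of $\St$, we find $|\chi_\rho|^2=\Gamma+1$. Otherwise we find $|\chi_\rho|^2=\Gamma+\epsilon(R_{\epsilon,1}+R_{\epsilon,\psi})$.
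\end{proof}

For a parameter $(\epsilon,\psi)$, we define a real function on $F$ by
$$f_{\epsilon,\psi}(y):=\sum_{\alpha\in T_\epsilon,\ u(\alpha)=y}\psi(\alpha).$$
We put $f_\rho=\frac12(f_{+,1}-f_{-,1})$ if $\rho$ is a twist of $\St$, and $f_\rho=\epsilon f_{\epsilon,\psi}$ otherwise. Then $|f_\rho|\leq2$, and the character table gives
\begin{equation}\label{frho}
\chi_\rho(s)=f_\rho(\tr s-2)\qquad\text{for all non-central }s\in\SL_2(F).
\end{equation}
In particular, $\chi_\rho$ is real on $\SL_2(F)$.

\subsection{Gauss sums and Mellin transforms}

For a parameter $(\epsilon,\psi)$ and a character $\theta$ of $F^\times$, we put
$$\CG_{\epsilon,\psi}(\theta):=\sum_{a\in E_\epsilon^\times}\psi(a/\overline a)\,\theta(\Nm a)\,e(\Tr a).$$
This is a product of two Gauss sums over $F$, or one Gauss sum over $\BF_{q^2}$. Hence $|\CG_{\epsilon,\psi}(\theta)|\leq q$, and $\CG_{+,1}(\theta)=\gs(\theta)^2$. We also put
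$$\nu(x):=\#\{y\in F:y^2-y=x\}-1 .$$

\begin{lem}\label{mellin}
(a) If $\theta^2\neq1$, then
$$\widehat\nu(\theta)=\theta(-1)\frac{\gs(\theta)^2}{\gs(\theta^2)},\qquad
\widehat f_{\epsilon,\psi}(\theta)=\psi(-1)\theta(-1)\frac{\CG_{\epsilon,\psi}(\overline\theta)}{\gs(\overline\theta^{\,2})}.$$

(b) If $\theta^2=1$, then $\widehat\nu(\theta)=-1$ and $|\widehat f_{\epsilon,\psi}(\theta)|\leq q$. Moreover, $|\widehat f_{\epsilon,\psi}(\theta)|=1$ unless $\sigma(\epsilon,\psi)\cong\St\otimes(\theta\circ\det)$.
\end{lem}

\begin{proof}
We have $\widehat\nu(1)=-1$. For $\theta\neq1$, we have $\widehat\nu(\theta)=\theta(-1)\sum_y\theta(y)\theta(1-y)$. The evaluation of Jacobi sums gives both claims about $\widehat\nu$.

Choose $\delta\in E_\epsilon^\times$ with $\overline\delta=-\delta$. In characteristic two we take $\delta=1$. We substitute $a=\delta b$ in \eqref{udisc}. Since $(a-\overline a)^2/\Nm a=-(\Tr b)^2/\Nm b$, we obtain
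$$\widehat f_{\epsilon,\psi}(\theta)=\psi(-1)\theta(-1)\sum_{\substack{b\in E_\epsilon^\times/F^\times\\ \Tr b\neq0}}\psi(b/\overline b)\,\overline\theta(\Nm b)\,\theta^2(\Tr b).$$
If $\theta^2\neq1$, then $\sum_{t\in F^\times}\overline\theta^{\,2}(t)e(t\Tr b)=\gs(\overline\theta^{\,2})\theta^2(\Tr b)$, which proves (a). If $\theta^2=1$, we are summing a character of $E_\epsilon^\times/F^\times$ over all elements but one. This character is trivial only when $\sigma(\epsilon,\psi)\cong\St\otimes(\theta\circ\det)$. This proves (b).
\end{proof}

\subsection{Kloosterman sheaves}

For two parameters $(\epsilon_i,\psi_i)$, $(\epsilon_j,\psi_j)$ and $y\in F^\times$, we define the Kloosterman sum
$$\Kl_{ij}(y):=\sum_{\substack{a\in E_{\epsilon_i}^\times,\ b\in E_{\epsilon_j}^\times\\ \Nm a\cdot\Nm b=y}}\psi_i(a/\overline a)\,\psi_j(b/\overline b)\,e(\Tr a+\Tr b).$$
Writing $\CG_i=\CG_{\epsilon_i,\psi_i}$, we have $\widehat{\Kl}_{ij}=\CG_i\CG_j$. We identify $T_+$ with $F^\times$, and we define a character of $\BF_{q^2}^\times$ by $\widetilde\psi_i(z)=\psi_i(z^{q+\epsilon_i})$. It is trivial only if $\psi_i$ is trivial. We need the following result of Katz. The appearance of these sheaves in the representation theory of $\GL_n(\BF_q)$ is discussed in \cite{Ze22}.

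\begin{thm}[{\cite[Sections 4.1, 7.4 and 8.8]{Ka88}}]\label{katz}
There is a lisse $\ell$-adic sheaf $\CK_{ij}$ on $\mathbb G_m/F$, of rank $4$ and pure of weight $3$, whose trace function is $-\Kl_{ij}$. Over $\BF_{q^2}$ it becomes the Kloosterman sheaf attached to the four characters $\widetilde\psi_i^{\pm1},\widetilde\psi_j^{\pm1}$. It is geometrically irreducible, and all its breaks at $\infty$ equal $1/4$. It is tame at $0$, and the characters occurring in its local monodromy at $0$ are these four characters.
\end{thm}

\begin{lem}\label{deligne}
Let $(\epsilon_0,\psi_0)=(+,1)$, and let $(\epsilon_i,\psi_i)$, $i=1,2,3$, be parameters with $\psi_1\neq1$ and $\psi_2\neq1$. Then
$$\Big|\frac1{q-1}\sum_\theta\CG_1(\theta)\CG_2(\theta)\overline{\CG_0(\theta)\CG_3(\theta)}\Big|\leq4q^{7/2}.$$
\end{lem}

\begin{proof}
By Parseval, the expression inside the absolute value is $\sum_{y}\Kl_{12}(y)\overline{\Kl_{03}(y)}$. This is $q^3$ times the sum of the trace function of $\mathcal F=\CK_{12}\otimes\CK_{03}^\vee$, which is pure of weight $0$. The trivial character occurs in the local monodromy at $0$ of $\CK_{03}$, but not in that of $\CK_{12}$. Hence these two geometrically irreducible sheaves are not geometrically isomorphic, and $H^2_c(\mathcal F)=0$. Also $H^0_c(\mathcal F)=0$. The sheaf $\mathcal F$ has rank $16$, is tame at $0$, and has breaks at most $1/4$ at $\infty$. The Grothendieck--Ogg--Shafarevich formula gives $\dim H^1_c(\mathcal F)\leq4$. By Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De80}, the Frobenius eigenvalues on this space have modulus at most $q^{1/2}$. The trace formula completes the proof.
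\end{proof}

\section{Proof of Theorem \ref{fourth}}\label{sec:proof}

\subsection{Setup and reduction to a trilinear estimate}

We realize $\rho\otimes\overline\rho$ on $\CH=\End(V)$, with the inner product $\langle X,Y\rangle=\tr(XY^*)$ and the action $g\cdot X=\rho(g)X\rho(g)^{-1}$. Norms of elements of $\CH$ are taken for this inner product. Let $\Pi_\sigma X=d_\sigma\BE_g\,\chi_\sigma(g)\,g\cdot X$ be the projection onto the $\sigma$-isotypic part. We decompose
$$\CH=\CC\oplus\CE\oplus\CW$$
according to linear, exceptional and ordinary $\sigma$. We write $X^\CC,X^\CE,X^\CW$ for the components of $X$.

For $v\in V$, let $X_v=\langle\,\cdot\,,v\rangle v\in\CH$. Then $\|X_v\|=\|v\|^2$ and
\begin{equation}\label{square}
\langle g\cdot X_v,X_w\rangle=|\langle\rho(g)v,w\rangle|^2 .
\end{equation}
By Lemma \ref{mult}, $\CC$ has an orthogonal basis of at most two eigenvectors $U$ of $G$. Each $U^*U$ is a scalar by Schur's lemma, so we may take $U$ to be unitary. Then $\|U\|^2=d$ and $|\langle X_v,U\rangle|\leq\|v\|^2$. Hence
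\begin{equation}\label{linear}
\|X_v^\CC\|\ll q^{-1/2}\|v\|^2\qquad(v\in V).
\end{equation}
Schur's lemma also gives $\sum_{x\in\BP}P_x=\frac{r(q+1)}d\cdot I$, and the scalar is at most $2$. Writing $v_x=P_xv$, we get
\begin{equation}\label{mass}
\sum_{x\in\BP}\|v_x\|^2\leq2\|v\|^2 .
\end{equation}

From now on $v$ is a unit vector, and we put
$$D:=\sum_{x\in\BP}X_{v_x},\qquad Z:=X_v-D .$$
By \eqref{linear} and \eqref{mass}, we have $\|D\|\leq2$ and $\|Z^\CC\|\ll q^{-1/2}$. We will prove the following estimate.

\begin{prop}\label{trilinear}
For every generic $\sigma$, we have $\|\Pi_\sigma Z\|^2\ll q^{-1/2}$.
\end{prop}

This implies Theorem \ref{fourth}. Indeed, by \eqref{square} we have
$$|\langle\rho(g)v,w\rangle|^2-\Delta_{v,w}(g)=\langle g\cdot Z,X_w\rangle .$$
Schur orthogonality, with the Cauchy--Schwarz inequality on each multiplicity space, gives
$$\BE_g|\langle g\cdot Z,X_w\rangle|^2\leq\sum_\sigma\frac{\|\Pi_\sigma Z\|^2\,\|\Pi_\sigma X_w\|^2}{d_\sigma}.$$
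The linear characters contribute $O(q^{-2})$ by \eqref{linear}. Since $\sum_\sigma\|\Pi_\sigma X_w\|^2=1$, the generic $\sigma$ contribute $O(q^{-3/2})$ by Proposition \ref{trilinear}. We multiply by $|G|$ and obtain the theorem.

\subsection{The reciprocity identity}

For generic $\sigma$, we define an operator on $\CH$ by
$$S_\sigma Y:=d_\sigma\,\BE_g\,\chi_\sigma(g)\langle Y,\rho(g)\rangle\rho(g).$$
The summand does not depend on the lift of $g$ to $\GL_2(F)$. The operator $S_\sigma$ is self-adjoint and commutes with $G$. For $g,h\in G$, the commutator $[g,h]=ghg^{-1}h^{-1}$ is a well-defined element of $\SL_2(F)$. We put
$$K(\sigma,\tau):=\BE_{g,h}\,\chi_\sigma(g)\chi_\tau(h)\chi_\rho([g,h]).$$

\begin{lem}\label{recip}
Let $\sigma$ be generic.

(a) For every $v'\in V$, we have $\|\Pi_\sigma X_{v'}\|^2=\langle S_\sigma X_{v'},X_{v'}\rangle$.

(b) The operator norm of $S_\sigma$ is $O(1)$.

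(c) If $\tau$ is ordinary, then $S_\sigma$ acts on $\Pi_\tau\CH$ by the scalar $d_\sigma K(\sigma,\tau)$.
\end{lem}

\begin{proof}
We have $\langle g\cdot X_{v'},X_{v'}\rangle=|\langle\rho(g)v',v'\rangle|^2=|\langle X_{v'},\rho(g)\rangle|^2$. Averaging against $d_\sigma\chi_\sigma(g)$ gives (a).

By Schur orthogonality, $\BE_g|\langle Y,\rho(g)\rangle|^2=\|Y\|^2/d$. We separate the term $g=1$ and get
$$|\langle S_\sigma Y,Y\rangle|\leq d_\sigma\Big(\frac2d+\frac{d_\sigma d}{|G|}\Big)\|Y\|^2\ll\|Y\|^2 .$$
This gives (b).

By Lemma \ref{mult}, the space $\Pi_\tau\CH$ is irreducible, so $S_\sigma$ acts on it by a scalar. This scalar equals
$$\frac{\tr(\Pi_\tau S_\sigma)}{d_\tau}=d_\sigma\,\BE_{g,h}\,\chi_\sigma(g)\chi_\tau(h)\langle h\cdot\rho(g),\rho(g)\rangle .$$
The inner product is $\chi_\rho([h,g])$. It equals $\chi_\rho([g,h])$, because $\chi_\rho$ is real on $\SL_2(F)$.
\end{proof}

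The next three subsections prove the following bound.

\begin{prop}\label{kernel}
If $\sigma$ and $\tau$ are ordinary, then $K(\sigma,\tau)\ll q^{-3/2}$.
\end{prop}

We put $c(g,h):=\BE_k\,\chi_\rho([g,khk^{-1}])$. This function is symmetric, and it is a class function in each variable. We have
\begin{equation}\label{Kc}
K(\sigma,\tau)=\BE_{g,h}\,\chi_\sigma(g)\chi_\tau(h)c(g,h).
\end{equation}
We use two facts about $g,h\in\GL_2(F)$. First, taking determinants in $[g,h]-1=(gh-hg)g^{-1}h^{-1}$ gives
\begin{equation}\label{commtrace}
\tr[g,h]-2=-\frac{\det(gh-hg)}{\det g\,\det h}.
\end{equation}
Second, if $q$ is odd and $[g,h]=-1$, then $g$ and $h$ are conjugate to their negatives, so $\tr g=\tr h=0$.

\subsection{The degenerate classes}\label{sec:deg}

We show that the pairs in which $g$ or $h$ is not regular contribute $O(q^{-2})$ to \eqref{Kc}.

We have $c(1,h)=d$ and $\BE_h\chi_\tau(h)=0$. So the pairs with $g=1$ contribute zero, and the same holds for the pairs with $h=1$. By inclusion-exclusion, their union contributes $-d_\sigma d_\tau d/|G|^2\ll q^{-3}$.

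A proportion $1/(q+1)$ of the conjugates of $n$ commute with $n$. The others have a non-central commutator with $n$. Hence $c(n,n)\ll1$. By \eqref{weyl}, the pairs of non-trivial unipotent elements contribute $O(q^{-2})$.

By symmetry, it remains to treat $g=n$ and regular $h$. We lift $h$ to a matrix in $E_\epsilon^\times\setminus F^\times$ with determinant $m$. Its conjugacy class has $q(q+\epsilon)$ elements, and each $y\in F^\times$ is the lower left entry of exactly $q$ of them. For a conjugate $h'$ with lower left entry $y$, the commutator $[n,h']$ is non-central. By \eqref{commtrace}, its trace is $2+y^2/m$. Therefore \eqref{frho} gives
$$c(n,h)=\frac1q\sum_{y\in F^\times}f_\rho\Big(\frac{y^2}m\Big)+O\Big(\frac1q\Big)=\sum_{\theta^2=1}\frac{\widehat f_\rho(\theta)}q\,\theta(\det h)+O\Big(\frac1q\Big).$$
Here $\widehat f_\rho(\theta)\ll q$. The character $\chi_\tau$ is orthogonal to $\theta\circ\det$. Hence, by \eqref{weyl},
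$$\frac1{|G|}\sum_{h\text{ regular}}\chi_\tau(h)\theta(\det h)=-\frac{d_\tau}{|G|}-\frac{\chi_\tau(n)}q\ll\frac1q .$$
The class of $n$ has density $1/q$, so these pairs also contribute $O(q^{-2})$.

\subsection{The regular classes}

\begin{lem}\label{commutator}
Let $\alpha_i\in T_{\epsilon_i}\setminus\{1\}$ for $i=1,2$. Then
$$c(t_{\alpha_1},t_{\alpha_2})=\epsilon_1\epsilon_2\frac{|T_{\epsilon_1}||T_{\epsilon_2}|}{|G|}\sum_{x\in F^\times}\nu(x)f_\rho\big(u(\alpha_1)u(\alpha_2)x\big)+\kappa+O(\mathbf 1_{\alpha_1=\alpha_2=-1}),$$
where $\kappa\ll1$ depends only on $\rho$, $\epsilon_1$ and $\epsilon_2$.
\end{lem}

\begin{proof}
Let $g\in E_{\epsilon_1}^\times$ and $h_0\in E_{\epsilon_2}^\times$ be lifts of $t_{\alpha_1}$ and $t_{\alpha_2}$. Let $h=kh_0k^{-1}$, with $k$ uniformly distributed in $G$. We put
$$x:=-\frac{\det(gh-hg)}{\disc g\cdot\disc h}.$$
By \eqref{udisc} and \eqref{commtrace}, we have $\tr[g,h]-2=u(\alpha_1)u(\alpha_2)x$. Any other generator of $E_{\epsilon_1}$ has the form $sg+s'$ with $s\in F^\times$ and $s'\in F$, and similarly for $h_0$. Hence $x$ depends only on $k$, and not on $\alpha_1,\alpha_2$. The same is true of the condition $gh=hg$.

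We now find the distribution of $x$. We identify $M_2(F)$ with $\End_F(E_{\epsilon_1})=E_{\epsilon_1}\oplus E_{\epsilon_1}j$, where $j$ is the involution. For $h=a+bj$, we have
$$\tr h=\Tr a,\qquad\det h=\Nm a-\Nm b,\qquad gh-hg=(g-\overline g)bj .$$
Thus $x=-\Nm b/\disc h$. The matrix $h$ is uniformly distributed among the $|G|/|T_{\epsilon_2}|$ matrices with trace $t=\tr h_0$ and determinant $m=\det h_0$. Put $\delta_0=t^2-4m\neq0$. A given $x\neq0$ arises exactly when $\Nm b=-\delta_0x$ and $a$ has the characteristic polynomial
$$Q_x(X)=X^2-tX+m-\delta_0x .$$
There are $|T_{\epsilon_1}|$ choices of $b$. If $Q_x$ has $1+s(x)$ distinct roots in $F$, then there are $1+\epsilon_1s(x)$ choices of $a$.

We have $s(0)=\epsilon_2$, and we claim that $s(x)=\epsilon_2\nu(x)$. For odd $q$, this holds because $Q_x$ has discriminant $\delta_0(1+4x)$. For even $q$, we have $\delta_0=t^2$. The claim then follows from $s(x)=(-1)^{\Tr_{F/\BF_2}(m/t^2+x)}$ and $\nu(x)=(-1)^{\Tr_{F/\BF_2}(x)}$. Hence each $x\neq0$ has probability
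$$\frac{|T_{\epsilon_1}||T_{\epsilon_2}|}{|G|}\big(1+\epsilon_1\epsilon_2\nu(x)\big)\ll\frac1q .$$

If $x\neq0$, then $\chi_\rho([g,h])=f_\rho(u(\alpha_1)u(\alpha_2)x)$ unless $[g,h]=-1$. This exception requires $\alpha_1=\alpha_2=-1$, and it determines $x$. So it produces an error $O(d/q)=O(1)$. The term $\epsilon_1\epsilon_2\nu(x)$ gives the main term of the lemma. The term $1$ gives $|T_{\epsilon_1}||T_{\epsilon_2}|\widehat f_\rho(1)/|G|$, which is bounded and independent of $\alpha_1,\alpha_2$.

If $x=0$, then $\chi_\rho([g,h])$ equals $d$ when $gh=hg$, and equals $f_\rho(0)$ otherwise. The first case means that $b=0$, and it has probability $O(q^{-2})$. Hence the contribution of $x=0$ is also bounded and independent of $\alpha_1,\alpha_2$.
\end{proof}

We insert Lemma \ref{commutator} into \eqref{Kc}, and we apply \eqref{weyl} in both variables. The constants $\kappa$ contribute $O(q^{-2})$ by \eqref{torussum}. The error term also contributes $O(q^{-2})$. Together with Section \ref{sec:deg}, we obtain
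\begin{equation}\label{Kmain}
K(\sigma,\tau)=\frac1{|G|}\sum_{u_1,u_2,x\in F^\times}\Phi_\sigma(u_1)\Phi_\tau(u_2)\nu(x)f_\rho(u_1u_2x)+O(q^{-2}),
\end{equation}
where
$$\Phi_\sigma(y):=\frac12\sum_{\epsilon=\pm1}\ \sum_{\alpha\in T_\epsilon,\ u(\alpha)=y}\epsilon\,\chi_\sigma(t_\alpha)\qquad(y\in F^\times).$$
If $\sigma=\sigma(\epsilon,\psi)$ with $\psi^2\neq1$, then $\Phi_\sigma=f_{\epsilon,\psi}$ on $F^\times$. If $\sigma=\St\otimes\omega$, then $\Phi_\sigma$ is the mean of the functions $f_{\epsilon,\psi}$ over the two parameters of $\sigma$.

\subsection{Mellin inversion and Deligne's theorem}

Let $(\epsilon_i,\psi_i)$, $i=1,2,3$, be parameters of $\sigma$, $\tau$ and $\rho^\flat$ respectively, and put $f_i=f_{\epsilon_i,\psi_i}$. By \eqref{Kmain}, Proposition \ref{kernel} follows once we show that
$$\Sigma:=\sum_{u_1,u_2,x\in F^\times}f_1(u_1)f_2(u_2)\nu(x)f_3(u_1u_2x)\ll q^{3/2}.$$
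Since $f_3$ is real, Mellin inversion gives
$$\Sigma=\frac1{q-1}\sum_\theta\widehat f_1(\theta)\widehat f_2(\theta)\widehat\nu(\theta)\overline{\widehat f_3(\theta)} .$$

Suppose that $\theta^2=1$. Since $\sigma\not\cong\rho^\flat$, Lemma \ref{mellin} (b) shows that $\widehat f_1(\theta)$ or $\widehat f_3(\theta)$ has modulus one. Hence these characters contribute $O(q)$.

Suppose that $\theta^2\neq1$. We have $\overline{\gs(\overline\theta^{\,2})}=\gs(\theta^2)$, $|\gs(\theta^2)|^2=q$ and $\gs(\theta)^2=\overline{\CG_0(\overline\theta)}$. By Lemma \ref{mellin} (a), the summand equals
$$\pm\,q^{-2}\,\CG_1(\overline\theta)\CG_2(\overline\theta)\overline{\CG_0(\overline\theta)\CG_3(\overline\theta)} .$$
The sign is $\psi_1(-1)\psi_2(-1)\psi_3(-1)$, which is independent of $\theta$. Since $|\CG_i|\leq q$, we may extend the sum of these expressions to all $\theta$ at the cost of $O(q)$. Both $\sigma$ and $\tau$ differ from $\St$, so $\psi_1\neq1$ and $\psi_2\neq1$. Lemma \ref{deligne} now gives
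$$|\Sigma|\leq4q^{3/2}+O(q).$$
This proves Proposition \ref{kernel}. By Lemma \ref{recip} (c), we conclude that
\begin{equation}\label{onW}
|\langle S_\sigma Y,Y\rangle|\ll q^{-1/2}\|Y\|^2\qquad(\sigma\text{ ordinary},\ Y\in\CW).
\end{equation}

\subsection{The exceptional representations}

Let $\CH_x=P_x\CH P_x$, which has dimension $r^2\leq4$. Let $\CL=\bigoplus_{x\in\BP}\CH_x$ be the external orthogonal direct sum. Let $\iota:\CL\to\CH$ be the summation map. It commutes with $G$, and $\iota^*Y=(P_xYP_x)_x$. If $\rho$ is cuspidal, then $\CL=\CE=0$, and the next lemma is trivial.

\begin{lem}\label{except}
The map $\iota$ has norm $O(1)$, and its image lies in $\CC\oplus\CE$. Moreover, $\|Z^\CE\|\ll q^{-1/2}$.
\end{lem}

\begin{proof}
The action of $G$ on $\BP$ is doubly transitive, so $\tr(P_xP_y)$ is the same for all $x\neq y$. Since $\sum_{y\neq x}\tr(P_xP_y)\leq2r-r\leq2$, we have
\begin{equation}\label{angle}
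\|P_xP_y\|_{\mathrm{op}}^2\leq\tr(P_xP_y)\leq2/q\qquad(x\neq y).
\end{equation}
Write $\iota^*\iota=I+\Omega$. The diagonal blocks of $\Omega$ vanish. By \eqref{angle}, the other blocks have norm at most $2/q$. Hence $\Omega$ has Hilbert--Schmidt norm $O(1)$, and $\iota$ has norm $O(1)$.

Let $\CL'$ be the sum of the generic constituents of $\CL$. The operator $\Omega$ is self-adjoint and commutes with $G$. So each of its eigenvalues on $\CL'$ has multiplicity at least $q-1$, and is therefore $O(q^{-1/2})$. For large $q$, we get
\begin{equation}\label{lower}
\|\iota L\|\geq\tfrac12\|L\|\qquad(L\in\CL').
\end{equation}

The representation $\CL$ is induced from the representation $\End(P_\infty V)$ of the Borel subgroup. For a principal series, $P_\infty V$ is the sum of the two characters $a\mapsto\xi(a)$ and $a\mapsto\xi(\overline a)$. Thus $\CL$ has the character $2R_{+,1}+2R_{+,\psi}$. For a twist of $\St$, it has the character $R_{+,1}$. In both cases $\CL'\cong\CE$ by Lemma \ref{mult}. It follows that $\iota\CL\subset\CC\oplus\CE$. By \eqref{lower}, we also have $\iota\CL'=\CE$.

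We may therefore write $Z^\CE=\iota L$ with $\|L\|\leq2\|Z^\CE\|$. Then $\|Z^\CE\|^2=\langle\iota^*Z,L\rangle$, so $\|Z^\CE\|\leq2\|\iota^*Z\|$. We note that $P_yX_vP_y=X_{v_y}$. By \eqref{angle} and \eqref{mass}, this gives
$$\|P_yZP_y\|=\Big\|\sum_{x\neq y}P_yX_{v_x}P_y\Big\|\leq\sum_{x\neq y}\|P_yv_x\|^2\leq\frac4q .$$
We square and sum over $y$, and we obtain $\|\iota^*Z\|^2\ll1/q$.
\end{proof}

\subsection{Completion of the proof}

We now prove Proposition \ref{trilinear}. For exceptional $\sigma$, it follows from Lemma \ref{except}.

Let $\sigma$ be ordinary. Each $X_{v_x}$ lies in $\CC\oplus\CE$. Hence $\Pi_\sigma Z=\Pi_\sigma X_v$ and $Z^\CW=X_v^\CW$. We have
$$X_v=D+X_v^\CW+(Z^\CC+Z^\CE),\qquad\|Z^\CC+Z^\CE\|\ll q^{-1/2}.$$
The operator $S_\sigma$ preserves $\CW$, and $D$ is orthogonal to $\CW$. By Lemma \ref{recip} (a), (b) and \eqref{onW}, we obtain
$$\|\Pi_\sigma Z\|^2=\langle S_\sigma X_v,X_v\rangle=\sum_{x,y\in\BP}\langle S_\sigma X_{v_x},X_{v_y}\rangle+O(q^{-1/2}).$$

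For $x=y$, we apply Lemma \ref{recip} (a) again, now to $v_x$. It gives
$$\langle S_\sigma X_{v_x},X_{v_x}\rangle=\|\Pi_\sigma X_{v_x}\|^2=0 .$$

For $x\neq y$, we consider the block $\CH_x\to\CH_y$ of the operator $\iota^*S_\sigma\iota$. This operator commutes with $G$, so all these blocks have the same Hilbert--Schmidt norm. Its operator norm is $O(1)$, and $\dim\CH_x\leq4$. Hence, for fixed $x$, the squares of the Hilbert--Schmidt norms of these $q$ blocks have a bounded sum. So every such block has norm $O(q^{-1/2})$. By \eqref{mass},
$$\sum_{x\neq y}|\langle S_\sigma X_{v_x},X_{v_y}\rangle|\ll q^{-1/2}\Big(\sum_x\|v_x\|^2\Big)^2\ll q^{-1/2}.$$
This proves Proposition \ref{trilinear}, and hence Theorem \ref{fourth}. \qed

\section{Proof of Theorem \ref{gap} and the corollaries}

Since $\rho(g)P_x=P_{gx}\rho(g)$, we have
\begin{equation}\label{diag}
\Delta_{v,w}(g)\leq\sum_{x\in\BP}\|P_xv\|^2\,\|P_{gx}w\|^2 .
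\end{equation}

\subsection{The spectral gap}

For the upper bound, we may assume that $q$ is large. Then every non-trivial irreducible representation of $\SL_2(F)$ occurs in the restriction of some $\rho$ as in Theorem \ref{fourth}. Let $v,w\in V$ be unit vectors. The map $\SL_2(F)\to G$ is at most two-to-one. The Cauchy--Schwarz inequality and Theorem \ref{fourth} give
$$\Big|\sum_g\mu(g)\langle\rho(g)v,w\rangle\Big|^2\leq\sum_g\mu(g)|\langle\rho(g)v,w\rangle|^2\leq\sum_g\mu(g)\Delta_{v,w}(g)+Cq^{3/4}\|\mu\|_2 .$$
By \eqref{diag} and \eqref{mass}, we have
$$\sum_g\mu(g)\Delta_{v,w}(g)\leq\sum_{x,y}\|P_xv\|^2\|P_yw\|^2\,\mu(\{g:gx=y\})\leq4\beta(\mu).$$
This proves the upper bound.

For the lower bound, we use the vectors $e_x=\mathbf 1_{\{x\}}-\frac1{q+1}$ in $\St$. They have norm less than one, and
$$\sum_g\mu(g)\langle ge_x,e_y\rangle=\mu(\{g:gx=y\})-\frac1{q+1}.$$
This completes the proof of Theorem \ref{gap}. \qed

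\subsection{Products of sets}

We prove Corollary \ref{cover}. Let $\mu_i$ be the uniform measure on $A_i$. We put $s=6/(k+2)$ and $C_1=\max(1,4C^2)$. Theorem \ref{gap} gives $\lambda(\mu_i)^2\leq q^{-s/2}$. We subtract from $\mu_k$ its mean and apply the Cauchy--Schwarz inequality. For every $g\in\SL_2(F)$, we obtain
$$\Big|\mu_1*\cdots*\mu_k(g)-\frac1{q^3-q}\Big|\leq\|\mu_1\|_2\|\mu_k\|_2\prod_{i=2}^{k-1}\lambda(\mu_i)\leq q^{-\frac32-s-\frac{(k-2)s}4}=q^{-3}.$$
Hence the convolution is positive everywhere. \qed

\subsection{M\"obius transformations and cross-ratios}\label{sec:mob}

We prove Corollary \ref{mobius}. We take $\rho=\St$ and
$$v=\mathbf 1_A-a,\qquad w=\mathbf 1_B-b,\qquad a=\frac{|A|}{q+1},\quad b=\frac{|B|}{q+1},\quad m=\frac{|A||B|}{q+1}.$$
Then $\|v\|^2\leq|A|$, $\|w\|^2\leq|B|$ and $\langle\rho(g)v,w\rangle=k(g)-m$. The space $P_xV$ is spanned by $e_x$, so $\|P_xv\|^2=(1+1/q)|v(x)|^2$. We have $|v|^2\leq\mathbf 1_A+a^2$ and $|w|^2\leq\mathbf 1_B+b^2$. Hence \eqref{diag} gives
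$$\Delta_{v,w}(g)\leq\tfrac94\,(k(g)+3m).$$
If $k(g)\geq\max(16,4m)$, it follows that
$$(k(g)-m)^2-\Delta_{v,w}(g)\geq\tfrac9{16}k(g)^2-4k(g)\geq\tfrac5{16}k(g)^2 .$$
Now \eqref{rich} follows from Theorem \ref{fourth} by homogeneity.

We pass to cross-ratios in the usual way (see \cite{Ru17}). Take $B=A$. Let $N(z)$ be the number of ordered quadruples of distinct points of $A$ with cross-ratio $z$. Two quadruples have the same cross-ratio if and only if some $g\in G$ maps one to the other, and this $g$ is unique. Hence
$$\sum_zN(z)^2=\sum_gk(g)(k(g)-1)(k(g)-2)(k(g)-3).$$
Since $G$ is sharply $3$-transitive, we have $\sum_gk(g)(k(g)-1)(k(g)-2)\leq|A|^6$. We use this for $k(g)<\max(16,4|A|^2/q)$, and we use \eqref{rich} for the other $g$. We obtain
$$\sum_zN(z)^2\ll|A|^6+\frac{|A|^8}q+q^{3/2}|A|^4\ll\frac{|A|^8}q+q^{3/2}|A|^4 .$$
As $\sum_zN(z)\gg|A|^4$, the Cauchy--Schwarz inequality completes the proof. \qed

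\subsection{Optimality}\label{sec:sharp}

Let $q=q_0^2$ be large. We take $A=B=\BP^1(\BF_{q_0})$ in Section \ref{sec:mob}, and we rescale $v=w$ to have norm one. This vector is fixed by $\PGL_2(\BF_{q_0})$, and $\|P_xv\|^2\ll1/q_0$ for all $x$. By \eqref{diag} and \eqref{mass}, we have $\Delta_{v,v}\ll1/q_0$. Hence the sum in Theorem \ref{fourth} is $\gg q_0^3=q^{3/2}$, as claimed in Remark \ref{sharp2}.

Finally, let $\mu$ be the uniform measure on $K$ distinct cosets $g_i\SL_2(\BF_{q_0})$. The orbits of $\SL_2(\BF_{q_0})$ on $\BP$ have sizes $q_0+1$ and $q_0^2-q_0$. Hence $\beta(\mu)\leq1/(q_0+1)$. Since $k(g)\geq0$ and $m\ll1$, we have $\langle\rho(g)v,v\rangle\geq-O(1/q_0)$ for every $g$. Therefore
$$\lambda(\mu)^2\geq\Big\|\frac1K\sum_{i=1}^K\rho(g_i)v\Big\|^2\geq\frac1K-O\Big(\frac1{q_0}\Big).$$
This proves the claim in Remark \ref{sharp1}.

\end{document}
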